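\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{assump}{Assumption}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Online Sparse Regression on Arbitrary Streams\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guarantees for efficient online sparse regression typically require well-conditioned covariates, and those for expanding feature sets also require faithfulness. Without such conditions, the standard choices are regret linear in the dimension $p$ or a search over $p^s$ supports. We show that, for prediction at any fixed sparsity $s$, neither the conditions nor the search is needed. We give a deterministic algorithm whose running time is polynomial with an exponent independent of $s$. Its squared-loss regret against $s$-sparse linear predictors is $p^{o(1)}$ on every time interval of every bounded stream. The data may be chosen by an adaptive adversary, features may appear at any time, and the horizon and coefficients may be as large as $\exp(p^{o(1)})$. The main tool is a causal filter that removes the cancellation from all sparse combinations of the features at once. Consequences include oracle inequalities for expanding observables and for changing coefficients.
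\end{abstract}

\section{Introduction}

Streaming data rarely come from a designed experiment. Neighbouring sensors report nearly the same quantity, new variables are added during collection, and the covariates often depend on earlier outcomes. \citet{YY} introduced a framework for online sparse regression with such \emph{expanding observables}. Their guarantees assume independent sub-Gaussian observations, restricted eigenvalues, a faithfulness condition and a separation structure on the covariance. Some conditions are needed to identify coefficients. For prediction, exhaustive search needs none of them, so their role is computational. In this work, we ask whether an efficient online method can do without them.

\subsection{Related work}

Statistical analyses of online sparse regression obtain fast rates under eigenvalue conditions \citep{Fan,YS,YY}. For arbitrary sequences, online ridge regression has regret of order $p$, up to logarithms \citep{Vovk,AW}. Exponentiated gradient depends logarithmically on $p$, but polynomially on the $\ell_1$ norm of the coefficients \citep{KW}, which can be enormous under collinearity. Regret of order $s$, up to logarithms, is attained by exponential weighting \citep{Ger}, or by aggregating ridge regressions over all $p^s$ supports. Aggregating over unions of blocks of features gives regret about $sp^{1-c}$ in time $p^{cs+O(1)}$. For a fixed polynomial running time, this regret exponent tends to one as $s$ grows.

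Hardness results apply when the learner must return a sparse vector \citep{ZWJ,LMW} or may read only a few features per round \citep{FKK}. For the latter model, see also \citet{KKLP} and \citet{Cao}. They do not cover a learner that reads all available features and predicts freely.

The closest earlier work concerns batch data. \citet{KKMR} proposed adapting the dictionary of features to the design. For arbitrary covariance, they obtained a dictionary of size about $p^{s-1/2}$, and noted that no method was known to use $f(s)p^{1-c}$ samples without brute-force search. \citet{CMS} gave a polynomial-time method for arbitrary designs when the support is uniformly random. They asked whether $o(p)$ samples and time $p^{o(s)}$ are possible for every support.

\subsection{Arbitrary-stream regime and challenges}

In round $t=1,\ldots,T$, the learner sees $x_t\in[-1,1]^p$, predicts $\widehat y_t$, and then sees $y_t\in[-1,1]$. Features that are not yet observable are recorded as zero, so $p$ is an upper bound on the eventual dimension. For $\kappa\ge1$, let $\mathcal B$ be the set of $s$-sparse vectors with $\|\beta\|_\infty\le\kappa$. The regret on an interval $I$ is
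\[
\Reg_I(\beta)=\sum_{t\in I}(y_t-\widehat y_t)^2-\sum_{t\in I}(y_t-x_t^\top\beta)^2 .
\]

There are three challenges. First, $x_t^\top\beta$ may be a small difference of very large terms, in which case no single feature is useful. Second, a transformation fitted to past rows need not control the next row. An adversary can choose exactly the row on which it fails, so a batch method cannot simply be rerun. Third, the sparse dependencies among features emerge gradually, and the learner does not know which of them matter.

\subsection{Our contributions}

We construct an algorithm that uses $(pT)^{O(1)}$ operations and guarantees, for all intervals $I$ and all $\beta\in\mathcal B$,
\begin{equation}\label{eq:Psi}
\Reg_I(\beta)\le\Psi:=\exp\Big\{C_s(\log p)^{1-2^{-s}}\big(\log\log(p\kappa T)\big)^{2^{-s}}\Big\},
\end{equation}
whenever $\Psi\le p$. Here $C_s$ depends only on $s$, and the exponent in the running time is absolute. For fixed $s$ and $\log(\kappa T)=p^{o(1)}$, the regret is $p^{o(1)}$. To our knowledge, no regret bound $p^{1-c}$, with $c>0$ independent of $s$, was known for arbitrary streams in time $p^{o(s)}$.

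For the first challenge, we split a sparse predictor into pieces indexed by subsets of its variables, as in an analysis of variance. For the second, we compute the pieces by a causal filter. One matrix identity shows that nested pieces cannot cancel and that the other pieces are spread over many directions. For the third, we show that the pairs of pieces that remain correlated form small clusters, on which we recurse online.

Several ingredients come from earlier work. Adapting the dictionary and reusing the current predictor as a feature follow \citet{KKMR}. The clustering lemma adapts the random-walk argument of \citet{ABS}, and its online maintenance uses the merging scheme of \citet{BS}. The filter identity is in the spirit of energy relations for adaptive filters \citep{SR}. The prediction step combines sleeping experts \citep{FSSW}, restarts \citep{HS} and online boosting \citep{BHKL}.

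Section~\ref{sec:method} describes the method and Section~\ref{sec:theory} states its guarantees. Section~\ref{sec:disc} discusses their limits. All proofs are in the Supplementary Material below.

\textbf{\textit{Notations.}} We write $[k]=\{1,\ldots,k\}$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_F$ the Frobenius norm. Coordinate vectors are denoted by $e$. For symmetric matrices, $\preceq$ is the semidefinite order. Operations are counted in exact real arithmetic, including comparisons and elementary functions.

\section{Nested Adaptive Filtering}\label{sec:method}

We append a spare coordinate to $x_t$ and continue to write $p$ for the dimension. This affects only $C_s$. Put
\begin{gather*}
k=s+1,\quad K=2^k,\quad \Xi=p\kappa T,\quad R=\lceil10\log\Xi\rceil,\quad \delta=\Xi^{-4},\\
\nu=(56K^{2k+2})^{-1},\quad N=(kp)^2,\quad G=\lfloor\log_2N\rfloor+1,\quad n_{\max}=T+2p^5 .
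\end{gather*}
Starting from $\alpha_1=1$ and $b_1=2R$, define for $\ell=2,\ldots,k$
\begin{equation}\label{eq:par}
\begin{gathered}
\lambda_\ell=\big\lceil(\log p/\log b_{\ell-1})^{1/2}\big\rceil,\qquad \rho_\ell=(2N)^{-1/(2\lambda_\ell)},\\
q_\ell=\lceil32\rho_\ell^{-2}\log(2N)\rceil,\qquad g_\ell=2(2K^2Gq_\ell)^K,\\
\alpha_\ell=128\,\alpha_{\ell-1}g_\ell^2\rho_\ell^{-4}\big(4R^3b_{\ell-1}^2/\nu^2\big)^{2\lambda_\ell},\qquad b_\ell=20RK\alpha_\ell b_{\ell-1}.
\end{gathered}
\end{equation}
The $\alpha_\ell$ are weights and the $b_\ell$ are energy budgets. A refinement will have $q_\ell$ branches and will shrink a cluster by the factor $g_\ell/2$.

\subsection{The nested filter}

A \emph{position} is a pair $(i,a)\in[k]\times[p]$, read as ``feature $a$ fills slot $i$''. A \emph{type} is a nonempty set $S\subseteq[k]$. A \emph{cell system} gives, for each type $S$, a partition of $S\times[p]$ into \emph{cells} of type $S$ and \emph{level} $|S|$, subject to two rules. Cells of level one, called \emph{leaves}, are single positions. If $S\subseteq U$, each cell of type $S$ lies in a cell of type $U$.

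Cells of different types are regarded as different. We write $u<v$ if $u\subseteq v$ and the type of $u$ is a proper subset of the type of $v$. A tuple $(a_1,\ldots,a_k)$ \emph{fits} the system if, for each type $S$, the positions $(i,a_i)$, $i\in S$, lie in one cell $v_S$ of type $S$. We call the $v_S$ the cells of the tuple. In the \emph{root system}, each type with $|S|\ge2$ has a single cell, so every tuple fits.

The filter works in a Euclidean space with one coordinate for each position. There is also an \emph{auxiliary} coordinate $(v,j)$ for each non-leaf cell $v$ and each $j\in[n_{\max}]$. Let $I_{\rm aux}$ be the projection on the auxiliary coordinates. A cell $v$ \emph{owns} its positions and the auxiliary coordinates of all cells $u\le v$. A row $x$ is embedded by giving position $(i,a)$ the value $x_a$ and each auxiliary coordinate the value zero. A cell $v$ of level $\ell$ has weight $w_v=\alpha_\ell/|v|$.

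\begin{alg}[Nested filter]\label{alg:filter}
Initially all coordinates are active. Set $z_{v,0}=e_v/\kappa$ for leaves and $z_{v,0}=0$ otherwise. Each row $x_t$ is processed in one or more \emph{steps}, numbered $r=1,2,\ldots$ over the life of the filter. Step $r$ uses a scale $c_r>0$ and proceeds as follows.
\begin{enumerate}
\item Form $\Phi_r=I_{\rm aux}+\sum_vw_v\sum_{j<r}z_{v,j}z_{v,j}^\top$. Let $\mu_r$ be the vector supported on the active coordinates that satisfies $\Phi_r\mu_r=c_rx_t$ on those coordinates.
\item For each cell, set $H_v(r,j)=w_v\ip{z_{v,j}}{\mu_r}$ for $0\le j<r$, and $H_v(r,j)=0$ for $j\ge r$. These numbers are linear in $c_r$. Take the largest $c_r$ such that the squared scales of the current round sum to at most one and
\[
D_v(r):=\sum_{u\le v}\frac{w_v}{w_u}\|H_u(r,\cdot)\|^2\le\nu\quad\text{for all }v.
\]
\item Set $f_{v,r}=\sum_{j<r}H_v(r,j)z_{v,j}$ and
\begin{equation}\label{eq:record}
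z_{v,r}=\sum_{u\le v}f_{u,r}+\delta e_{(v,r)},
\end{equation}
omitting the last term for leaves.
\item If a cell $v$ of level $\ell$ now has $\|H_v\|_F^2>b_\ell-1$, permanently deactivate all coordinates it owns.
\end{enumerate}
The round ends when its squared scales sum to one. Each cell then outputs the vector $\phi_v(t)=\sum_rc_rH_v(r,\cdot)$, summed over the steps of the round.
\end{alg}

The matrix $\Phi_r$ is positive definite, and $z_{v,r}$ is supported on coordinates owned by $v$. The vectors $f_{v,r}$ split the scaled row among the cells, and $z_{v,r}$ records the share of $v$ and its subcells. The auxiliary coordinates serve only to prevent exponential growth in the recursion.

\subsection{Online refinement}

For a set $J$ of steps, let $H_v[J]$ consist of the rows of $H_v$ indexed by $J$. Consider cells $u,v$ of incomparable types $S,S'$ that lie in a common cell of type $S\cup S'$. After $n$ steps, this pair is \emph{flagged} if
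\begin{equation}\label{eq:flag}
\sum_J\big\|H_u[J]^\top H_v[J]\big\|_F^2>\nu^2/R,
\end{equation}
where $J$ ranges over the dyadic intervals contained in $[n]$. The sum increases with $n$, so flags are permanent.

A set of flagged pairs of types $S,S'$ is a graph on cells, and it defines a \emph{refinement of type} $U=S\cup S'$. Mark each position $(i,a)$, $i\in U$, by the connected component of its type-$S$ cell if $i\in S$, and of its type-$S'$ cell otherwise. Use a blank mark when that cell meets no edge. Then split each cell whose type is contained in $U$ according to the marks. The result is again a cell system.

\begin{alg}[Forest of filters]\label{alg:forest}
Each node has a cell system and runs Algorithm~\ref{alg:filter} afresh from the round of its birth. In each round, start a new root with the root system. Visit the nodes from the top down, including those born in this round. Each node processes $x_t$ and then does the following for each unordered pair of incomparable types $S,S'$, with $\ell=|S\cup S'|$.
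\begin{enumerate}
\item Put the newly flagged pairs, if any, in a new \emph{group}. While two groups have the same value of $\lfloor\log_2(\text{size})\rfloor$, merge them and delete the subtrees attached to them.
\item If a new group results, split it into at most $q_\ell$ classes by Lemma~\ref{lem:cover}. For each class, attach a child with the corresponding refinement. Omit the child if its path from the root would contain more than $\log(kp)/\log(g_\ell/2)$ refinements of type $S\cup S'$.
\end{enumerate}
\end{alg}

A \emph{feature map} $\phi$ is the output sequence of one cell of one node. It is alive as long as the node is. Algorithm~\ref{alg:forest} does not use the responses.

\subsection{Prediction}

Let $\operatorname{clip}$ denote projection on $[-1,1]$, and put $c_0=\nu^2/\{8K^2(b_k+1)\}$.

\begin{alg}[Boosted prediction]\label{alg:predict}
Set $\widehat y_t^{\,0}=0$. Each stage $m=1,\ldots,\lceil c_0^{-1}\log T\rceil$ runs its own copy of Algorithm~\ref{alg:forest} on $x_t$, with $\widehat y_t^{\,m-1}$ in the spare coordinate. Each feature map starts with a vector $\vartheta_\phi=0$ and a weight $W_\phi=1$, and predicts
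\[
\widehat y_t^{\,\phi}=\operatorname{clip}\big(\widehat y_t^{\,m-1}+\ip{\vartheta_\phi}{\phi(t)}\big).
\]
The stage prediction $\widehat y_t^{\,m}$ is the $W$-weighted average over its live maps. The last stage gives $\widehat y_t$. After $y_t$ is seen, each live map is updated by
\[
\vartheta_\phi\leftarrow\vartheta_\phi+(y_t-\widehat y_t^{\,\phi})\phi(t),\qquad
W_\phi\leftarrow W_\phi\exp\big[\{(y_t-\widehat y_t^{\,m})^2-(y_t-\widehat y_t^{\,\phi})^2\}/8\big].
\]
\end{alg}

\section{Theoretical Analysis}\label{sec:theory}

We first state the conditions, then three structural lemmas, and finally the main results.

\subsection{Basic regularity conditions}

The following assumptions are in force throughout, with $C_s$ in \eqref{eq:Psi} sufficiently large.

\begin{assump}[Bounded data]\label{a:bounded}
For all $t$, $\|x_t\|_\infty\le1$ and $|y_t|\le1$.
\end{assump}

\begin{assump}[High dimension]\label{a:dim}
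We have $p\ge16$ and $\Psi\le p$.
\end{assump}

Assumption~\ref{a:dim} describes the range in which $\Psi$ improves on the dimension. Neither assumption restricts the dependence among features or across rounds.

The bound $\kappa$ is no restriction for data of moderate precision. Suppose all entries are multiples of $2^{-L}$. On any interval, a best $s$-sparse fit can be chosen on linearly independent columns, and Cramer's rule bounds its coefficients by $(s4^LT)^s$. Thus, when $L$ and $\log T$ are $p^{o(1)}$, we may compete with \emph{all} $s$-sparse vectors.

\subsection{Stability of the filter and clustering of flagged pairs}

Consider a filter after $n$ steps. For a non-leaf cell, column $0$ of $H_v$ vanishes, so we regard $H_v$ as a strictly lower triangular $n\times n$ matrix. Put
\[
L_v=I-H_v,\qquad A_v=\sum_{u<v}\frac{w_v}{w_u}H_uH_u^\top .
\]
The filter is designed so that $L_vL_v^\top$ is close to $I-A_v$ for every input. This bounds both matrices.

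\begin{lem}\label{lem:filter}
We always have $n\le n_{\max}$, and $\|H_v\|_F^2\le b_\ell$ for every cell $v$ of level $\ell$. If $\ell\ge2$, then $A_v\preceq2I$ and $\|L_v\|\le1+\nu$. If in addition $\|L_v^{-1}\|\le e^R$, then $\|H_v\|_F^2\le b_\ell-1$.
\end{lem}

The bound on $L_v$ prevents a cell from cancelling its subcells. Any remaining cancellation must therefore involve a flagged pair.

\begin{lem}\label{lem:stable}
Suppose a filter has processed the rounds in $J$. Suppose $(a_1,\ldots,a_k)$ fits its cell system and no pair of the cells $v_S$ is flagged. For each $\beta$ supported on $\{a_1,\ldots,a_k\}$, there are vectors $\theta_S$ such that
\begin{equation}\label{eq:decomp}
x_t^\top\beta=\sum_S\ip{\phi_{v_S}(t)}{\theta_S}\quad(t\in J),\qquad
\|\theta_S\|\le\frac2\nu\Big\{\Big(\sum_{t\in J}(x_t^\top\beta)^2\Big)^{1/2}+\frac{\|\beta\|_\infty}\kappa\Big\}.
\end{equation}
\end{lem}

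The bound on $A_v$ says that the subcells of $v$ share no dominant direction. This forces the flagged pairs to cluster.

\begin{lem}\label{lem:cover}
Any set of flagged pairs of types $S,S'$ can be split, in polynomial time, into at most $q_\ell$ classes, where $\ell=|S\cup S'|$, with the following property. The cells in each connected component of a class have total size at most $2|c|/g_\ell$, where $c$ is the cell of type $S\cup S'$ containing them.
\end{lem}

\subsection{Main results: decomposition, regret, and prediction error}

The first result concerns the covariates alone. It represents every sparse predictor with coefficients comparable to its fitted values.

\begin{thm}\label{thm:decomp}
Algorithm~\ref{alg:forest} uses $(pT)^{O(1)}$ operations and creates at most $e^R$ feature maps, each with $\sum_t\|\phi(t)\|^2\le b_k$. For every $k$-sparse $\beta$, every interval can be split into at most $M=(G+1)^{K\lambda_2}$ subintervals $J$ on which \eqref{eq:decomp} holds. The $K-1$ maps used on $J$ are born in its first round and are alive throughout it. Both $b_k$ and $M$ are at most $\Psi$.
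\end{thm}

\begin{thm}\label{thm:regret}
Algorithm~\ref{alg:predict} is deterministic and uses at most $(pT)^{C}$ operations, for an absolute constant $C$. For every data sequence, every interval $I\subseteq[T]$ and every $\beta\in\mathcal B$,
\[
\Reg_I(\beta)\le\Psi .
\]
In particular, its regret against any sequence $\beta_1,\ldots,\beta_T\in\mathcal B$ with $m$ changes is at most $(m+1)\Psi$.
\end{thm}

The algorithm is not told the change points. Since the bound holds for each sequence, it also holds for adaptively collected data.

\begin{thm}\label{thm:stat}
\begin{enumerate}
\item[(1)] Let $Z_t$ be the full feature vector, and let $x_t$ be $Z_t$ with the unobserved entries set to zero. Let $m_t$ be the conditional mean of $y_t$ given $Z_t$, $x_t$ and the past. For every fixed interval $I$,
\[
E\sum_{t\in I}(\widehat y_t-m_t)^2\le\inf_{\beta\in\mathcal B}E\sum_{t\in I}(x_t^\top\beta-m_t)^2+\Psi .
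\]
If $m_t=Z_t^\top\beta_*$ with $\beta_*\in\mathcal B$, and the support of $\beta_*$ is observed from a fixed time $\tau$ on, then $E\sum_{t=\tau}^T(\widehat y_t-m_t)^2\le\Psi$.
\item[(2)] Let the $(x_t,y_t)$ be independent copies of $(x,y)$. Let $\bar f(x)$ be the average over $t$ of the prediction the algorithm would make on $x$ in round $t$. Then
\[
E\{y-\bar f(x)\}^2\le\inf_{\beta\in\mathcal B}E(y-x^\top\beta)^2+\Psi/T .
\]
\end{enumerate}
\end{thm}

Part (1) covers the observation scheme of \citet{YY}. While important variables are missing, the method competes with the best sparse predictor among the observed ones. Once they have all appeared, it competes with the true model, however many irrelevant features arrive later. No faithfulness, eigenvalue or minimal signal condition is used. Part (2) shows that $p^{o(1)}$ samples suffice for constant excess risk under every bounded random design, when $s$ is fixed and $\log\kappa=p^{o(1)}$.

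\section{Discussion}\label{sec:disc}

For fixed sparsity, neither ill-conditioning nor adversarial ordering forces an efficient online predictor to pay a power of the dimension. The result is asymptotic, and its constants are far too large for direct use, so we report no numerical experiments. The predictor does not select variables, and its memory is polynomial in $p$ and $T$. It therefore does not replace memory-light screening when the assumptions behind screening hold. We have also not analysed finite-precision arithmetic.

It remains to determine how far $\Psi$ can be reduced towards the order $s\log(p\kappa T)$ attained by exhaustive search, and how fast $s$ may grow with $p$. Another question is whether a similar mistake bound holds for sparse halfspaces with exponentially small margin.

\bigskip
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\subsection*{S1\quad Size of the parameters}

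Write $\Psi=e^{C_s\psi}$. Constants in $O_s(\cdot)$ depend only on $s$, and not on the choice of $C_s\ge1$. Assumption~\ref{a:dim} gives $\log\log\Xi\le\log p$ and $\log p\ge C_s$. Also $\log\log p\le\log b_1=O(\log\log\Xi)$.

By \eqref{eq:par}, $\log g_\ell=O_s(\lambda_\ell^{-1}\log p+\log b_1)$ and $\alpha_{\ell-1}\le b_{\ell-1}$. Hence
\[
\log b_\ell=O_s\big(\lambda_\ell\log b_{\ell-1}+\lambda_\ell^{-1}\log p\big)
=O_s\big(\sqrt{\log p\,\log b_{\ell-1}}+\log b_{\ell-1}\big).
\]
After $k-1=s$ iterations, this gives $\log b_k=O_s(\psi)$. Similarly, $\log M=O_s(\sqrt{\log p\,\log b_1})=O_s(\psi)$. We can therefore fix $C_s$ so that
\begin{equation}\label{eq:size}
\max\big\{b_k,\ M,\ 4/\nu,\ \lceil c_0^{-1}\log T\rceil,\ 1+c_0^{-1}M(1+4b_k+8R)\big\}\le\Psi\le p .
\end{equation}
In particular, $w_v\le p$, and a cell system has at most $Kkp\le p^3$ cells. Moreover, $n_{\max}\le\Xi^6$ and $1+\log_2n_{\max}\le R$.

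\subsection*{S2\quad Proof of Lemma~\ref{lem:filter}}

A step adds at most $\nu\le1$ to $\|H_v\|_F^2$. Once the coordinates owned by $v$ are deactivated, all later rows of $H_v$ vanish. Thus $\|H_v\|_F^2\le b_\ell$. The subcells of $v$ of a given type are disjoint, and $w_v/w_u\le\alpha_\ell|u|/|v|$, so
\begin{equation}\label{eq:trA}
\tr A_v\le K\alpha_\ell b_{\ell-1}\qquad(\ell\ge2).
\end{equation}
It follows that $\sum_rD_v(r)\le2b_\ell\le2p$ for every cell. A step that does not end its round has $D_v(r)=\nu$ for some $v$. There are at most $p^3\cdot2p/\nu\le2p^5$ such steps, so $n\le n_{\max}$.

We have $\Phi_r\succeq\kappa^{-2}I$ and $\Phi_r\succeq I_{\rm aux}$. An embedded row has squared norm at most $kp$. Therefore
\begin{equation}\label{eq:aux}
\sum_r\|I_{\rm aux}\mu_r\|^2\le\sum_r\mu_r^\top\Phi_r\mu_r\le\kappa^2kpT\le\Xi^2 .
\end{equation}

Fix a non-leaf cell $v$ and steps $1\le j<r$. For any cell $u$,
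\[
w_u\ip{f_{u,j}}{\mu_r}=\sum_{i<j}H_u(j,i)H_u(r,i)=(H_uH_u^\top)(r,j).
\]
Taking the inner product of \eqref{eq:record} at step $j$ with $w_v\mu_r$ gives
\[
H_v(r,j)=(H_vH_v^\top)(r,j)+A_v(r,j)+\delta w_v\mu_r(v,j).
\]
Let $E$ be the strictly lower triangular matrix with entries $\delta w_v\mu_r(v,j)$, and let $D$ be the diagonal matrix with entries $D_v(r)$. The last display and the definition of $D_v(r)$ yield the identity
\begin{equation}\label{eq:identity}
L_vL_v^\top+A_v=\Gamma,\qquad\Gamma:=I+D-E-E^\top .
\end{equation}
By \eqref{eq:aux}, $\|E\|_F\le\delta p\Xi\le\nu/4$. Hence $\frac12I\preceq\Gamma\preceq(1+\frac32\nu)I$. This proves $A_v\preceq2I$ and $\|L_v\|\le1+\nu$.

Now suppose $\|L_v^{-1}\|\le e^R$. Let $\xi_i\ge0$ be the eigenvalues of $\Gamma^{-1/2}A_v\Gamma^{-1/2}$. By \eqref{eq:identity}, $1-\xi_i\ge e^{-2R}/2$. The inequality $-\log(1-\xi)\le\xi\{1-\log(1-\xi)\}$ then gives $-\log(1-\xi_i)\le4R\xi_i$. Since $\det L_v=1$,
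\[
\log\det\Gamma=-\sum_i\log(1-\xi_i)\le8R\tr A_v .
\]
On the other hand, $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, so
\[
\log\det\Gamma\ge\tr D-\|D\|_F^2-2\|E\|_F^2\ge\tfrac12\tr D-1 .
\]
With \eqref{eq:trA}, we obtain $\|H_v\|_F^2\le\tr D\le16RK\alpha_\ell b_{\ell-1}+2\le b_\ell-1$. \qed

\subsection*{S3\quad Proof of Lemma~\ref{lem:stable}}

Call the positions $(i,a_i)$ and the auxiliary coordinates of the cells $v_S$ \emph{relevant}. By nesting, only the cells $v_S$ own relevant coordinates. We use the subscript $S$ in place of $v_S$. Since flags are permanent, no pair of these cells was flagged at any earlier step.

\emph{Step 1: an energy inequality.} Suppose all relevant coordinates are active during steps $1,\ldots,n$. Let $\omega$ be any vector supported on them, with position part $\omega_{\rm pos}$. Define
\[
P_S=(\ip{z_{S,j}}\omega)_{j=0}^n,\quad F_S=(\ip{f_{S,r}}\omega)_{r=1}^n=H_SP_S,\quad
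Q_U=\sum_{S\subsetneq U}F_S,\quad\bar P_U=Q_U+F_U .
\]
The equation for $\mu_r$ shows that, if step $r$ belongs to round $t$,
\begin{equation}\label{eq:total}
\bar P_{[k]}(r)=c_r\ip{x_t}\omega-\ip{\mu_r}{I_{\rm aux}\omega}.
\end{equation}
Put $\tau=\max\{\|\omega_{\rm pos}\|_\infty/\kappa,\ \delta\|I_{\rm aux}\omega\|\}$. We claim that
\begin{equation}\label{eq:energy}
\max_S\|P_S\|\le2\nu^{-1}\big(\|\bar P_{[k]}\|+\tau\big).
\end{equation}

By \eqref{eq:record} and the initialization, $P_U=\bar P_U+\epsilon_U$ with $\|\epsilon_U\|\le\tau$, where $\bar P_U$ is padded by a zero entry at index $0$. Let $V=\max_U\|\bar P_U\|$. If $V\le\tau/\nu$, the claim follows. So assume $\tau\le\nu V$.

For $|U|\ge2$ we have $L_UP_U=Q_U+\epsilon_U$. Lemma~\ref{lem:filter} gives
\[
\|Q_U\|\le(1+\nu)(\|\bar P_U\|+\tau)+\tau\le\|\bar P_U\|+4\nu V .
\]
Thus $\Delta_U:=\|\bar P_U\|^2-\|Q_U\|^2\ge-24\nu V^2$. This also holds for leaves, where $Q_U=0$.

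Next, $[n]$ is a disjoint union of at most $R$ dyadic intervals. For incomparable $S,S'$, the failure of \eqref{eq:flag} and the Cauchy--Schwarz inequality give $\|H_S^\top H_{S'}\|_F\le\nu$. Since $\|P_S\|\le2V$ for all $S$, we obtain $|\ip{F_S}{F_{S'}}|\le4\nu V^2$.

Because $\Delta_U=\|F_U\|^2+2\ip{F_U}{Q_U}$, expanding the square gives
\[
\|\bar P_{[k]}\|^2=\sum_U\Delta_U+\sum_{S,S'\text{ incomparable}}\ip{F_S}{F_{S'}},
\]
where the last sum is over ordered pairs. Therefore every $\Delta_U$ is at most $\Delta:=\|\bar P_{[k]}\|^2+28K^2\nu V^2$. By M\"obius inversion, $Q_U$ is a signed sum of the $\bar P_S$ with $S\subsetneq U$. Hence
\[
\|\bar P_U\|^2\le\Delta+K^2\max_{S\subsetneq U}\|\bar P_S\|^2 .
\]
Induction on $|U|$ gives $V^2\le K^{2k}\Delta=K^{2k}\|\bar P_{[k]}\|^2+V^2/2$. So $V\le\sqrt2K^k\|\bar P_{[k]}\|$, which proves \eqref{eq:energy}.

\emph{Step 2: relevant coordinates stay active.} We use induction on $n$. Under the hypothesis of Step 1, it suffices to show that no cell $v=v_S$ triggers deactivation at the end of step $n$.

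If $v$ is a leaf, take $\omega=e_v$. Then $\|\bar P_{[k]}\|\le\sqrt T$ and $\tau=1/\kappa$, so \eqref{eq:energy} gives $\kappa\|P_S\|\le\Xi^2$. For a leaf, the updates give $P_S(r)^2=\|H_v(r,\cdot)\|^2\sum_{j<r}P_S(j)^2$. Thus
\[
\prod_{r\le n}\big(1+\|H_v(r,\cdot)\|^2\big)=\kappa^2\|P_S\|^2\le\Xi^4 .
\]
As $x\le2\log(1+x)$ on $[0,1]$, we get $\|H_v\|_F^2\le8\log\Xi\le b_1-1$.

If $v$ is not a leaf, take $\omega=e_{(v,j)}$ with $j\le n$. No proper subcell owns this coordinate, so $Q_S=0$ and $P_S=\delta L_v^{-1}e_j$. By \eqref{eq:total} and \eqref{eq:aux}, $\|\bar P_{[k]}\|\le\Xi$. Then \eqref{eq:energy} gives $\|L_v^{-1}e_j\|\le2p(\Xi+\delta)/\delta\le\Xi^7$. Hence $\|L_v^{-1}\|\le\sqrt n\,\Xi^7\le\Xi^{10}\le e^R$, and Lemma~\ref{lem:filter} gives $\|H_v\|_F^2\le b_{|S|}-1$.

\emph{Step 3: conclusion.} Let $n$ be the last step of $J$. Place each nonzero coefficient of $\beta$ at one corresponding position $(i,a_i)$ to obtain $\omega$, and set $\theta_S=P_S$. By \eqref{eq:total}, $\sum_S(H_SP_S)(r)=c_rx_t^\top\beta$. Multiplying by $c_r$ and summing over the steps of round $t$ gives the identity in \eqref{eq:decomp}. Also $\|\bar P_{[k]}\|^2=\sum_{t\in J}(x_t^\top\beta)^2$, so \eqref{eq:energy} gives the norm bound. \qed

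\subsection*{S4\quad Proof of Lemma~\ref{lem:cover}}

Different cells $c$ of type $S\cup S'$ give vertex-disjoint graphs. We may treat each separately and unite the classes with the same index. Fix $c$ and drop the subscript $\ell$ from $\lambda,\rho,q,g$. For a cell $u<c$ of type $S$ or $S'$, put
\[
\pi_u=\frac{|u|}{2|c|},\qquad Y_u=\bigoplus_JH_u[J]H_u[J]^\top,
\]
with $J$ as in \eqref{eq:flag}. Let $B=Rb_{\ell-1}$, $\gamma=\nu^2/R$ and $\sigma=\alpha_{\ell-1}/\alpha_\ell$. Each step lies in at most $R$ of the intervals $J$, and every principal submatrix of $A_c$ is at most $2I$. Therefore
\[
\sum_u\pi_u\le1,\qquad\tr Y_u\le B,\qquad\sum_u\pi_uY_u\preceq\sigma I,
\]
and $\tr(Y_uY_v)\ge\gamma$ on every flagged pair. By \eqref{eq:par}, $\sigma=(\gamma/4B^2)^{2\lambda}\rho^4/(128g^2)$. We must obtain components of $\pi$-weight at most $1/g$.

\emph{Claim.} Let $\mathcal F$ be a nonempty set of flagged pairs, viewed as a graph without isolated vertices. Put $d_u=\deg(u)/(2|\mathcal F|)$, and suppose $d_u\ge\pi_u/4$ for each vertex. Then there is a nonempty vertex set $\mathcal C$ with $\pi(\mathcal C)\le1/g$ such that at least a fraction $\rho^2/16$ of the edges touching $\mathcal C$ lie inside it.

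\emph{Proof of the claim.} Call $u$ heavy if $d_u>g\pi_u$. The heavy vertices have total $\pi$-weight at most $1/g$. If at least half of the edges join two heavy vertices, they form the required set.

Otherwise let $Y'_u=0$ for heavy $u$ and $Y'_u=Y_u$ for the rest. Let $\mathsf W$ be the random-walk operator of the graph. It is a self-adjoint contraction of $L^2(d)$, and it acts on matrix-valued functions with the Frobenius inner product. The head of a uniformly random oriented edge is non-heavy with probability at least $1/4$, so $\ip Y{\mathsf WY'}\ge\gamma/4$. Also $\|Y\|,\|Y'\|\le B$. Jensen's inequality for the spectral measure gives
\[
\ip{Y'}{\mathsf W^{2\lambda}Y'}\ge\frac{\|\mathsf WY'\|^{2\lambda}}{\|Y'\|^{2\lambda-2}}\ge B^2(\gamma/4B^2)^{2\lambda}.
\]
Let $\chi_u=\mathbf 1_{\{u\}}/d_u$ and $h=\max_u\|\mathsf W^\lambda\chi_u\|^2$. The left side equals
\[
\sum_{u,v}d_ud_v\ip{\mathsf W^\lambda\chi_u}{\mathsf W^\lambda\chi_v}\tr(Y'_uY'_v)
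\le h\tr\Big\{\Big(\sum_ud_uY'_u\Big)^2\Big\}\le hg\sigma B,
\]
because the traces are nonnegative and $\sum_ud_uY_u'\preceq g\sigma I$. Hence $h\ge128g/\rho^4$.

Let $\chi$ attain the maximum. As $\|\chi\|^2\le2N$ and $h\ge1$, some $0\le j<\lambda$ has $\|\mathsf W^{j+1}\chi\|\ge\rho\|\mathsf W^j\chi\|$. Normalize $\mathsf W^j\chi$ and $\mathsf W^{j+1}\chi$ to unit norm, and call them $f$ and $f'$. They are nonnegative, and $f$ has mean at most $h^{-1/2}$. For a random oriented edge $(u,v)$, we have $Ef(u)f'(v)\ge\rho$ and $E\max\{f(u)^2,f'(v)^2\}\le2$. By the Cauchy--Schwarz inequality,
\[
\int_0^\infty\Pr\{f(u)^2>x,\ f'(v)^2>x\}\,dx=E\min\{f(u)^2,f'(v)^2\}\ge\rho^2/2 .
\]
Put $x_0=h\rho^4/16$. The range $x\le x_0$ contributes at most $E\min(f^2,x_0)\le\sqrt{x_0/h}=\rho^2/4$.

Let $\mathcal C_x=\{f^2>x\}\cup\{f'^2>x\}$. The fraction of edges inside $\mathcal C_x$ has integral at least $\rho^2/4$ over $x\ge x_0$. The fraction touching $\mathcal C_x$ is at most $2d(\mathcal C_x)$, whose integral is at most $4$. So some $x\ge x_0$ gives a nonempty set with the required ratio. Finally, $\pi(\mathcal C_x)\le4d(\mathcal C_x)\le8/x_0\le1/g$. This proves the claim.

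To build one class from the unassigned edges $\mathcal F_0$, start with $\mathcal F=\mathcal F_0$ and repeat the following until $\mathcal F$ is empty. If some vertex has degree in $(0,\pi_u|\mathcal F_0|/2)$, delete its edges from $\mathcal F$. Otherwise the claim applies. In that case, put the edges inside $\mathcal C$ in the class, and delete from $\mathcal F$ all edges touching $\mathcal C$.

Deletions of the first kind remove at most $|\mathcal F_0|/2$ edges in total. The class therefore receives at least $\rho^2|\mathcal F_0|/32$ edges. The successive sets $\mathcal C$ are disjoint, so each component has weight at most $1/g$. After $q$ classes, at most $N(1-\rho^2/32)^q<1$ edges remain. Each $\mathcal C$ is found in polynomial time by trying the heavy set and all starting vertices, powers and thresholds. \qed

\subsection*{S5\quad Proof of Theorem~\ref{thm:decomp}}

\emph{Size of the forest.} Give each root mass one. Give a child created by a refinement of level $\ell$ the mass of its parent divided by $2K^2Gq_\ell$. A node has at most $K^2G$ groups at a time, so its children have at most half of its mass in total. Each tree thus has total mass at most two.

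Since $2K^2Gq_\ell=(g_\ell/2)^{1/K}$, the refinements of one type along a path reduce the mass by a factor of at most $(kp)^{1/K}$. Every node therefore has mass at least $1/(kp)$, and a tree has at most $2kp$ nodes at a time. Nodes survive the round of their birth. Hence at most $2kpT^2$ nodes, and at most $2kp^4T^2\le e^R$ feature maps, are ever created.

Each node performs at most $n_{\max}$ steps of linear algebra in dimension at most $kp+p^3n_{\max}$. Flagging and splitting also take polynomial time. This gives the bound on the number of operations. By the Cauchy--Schwarz inequality, $\sum_t\|\phi_v(t)\|^2\le\|H_v\|_F^2\le b_k$.

\emph{Following a tuple.} Fix an interval and a tuple containing the support of $\beta$. In each round, define a path starting at the root born in the first round of the interval. Suppose it has reached a node that the tuple fits. If no pair of the tuple's cells is flagged after this round, stop and call the node \emph{responsible}. Otherwise take the pair that was flagged first, breaking ties by a fixed rule, and move to the child given by its group and class.

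We check that this child exists and that the tuple fits it. Let $U$ be the type of the refinement and $\ell=|U|$. The two cells are joined by an edge of the class, so all positions $(i,a_i)$, $i\in U$, receive the same non-blank mark. The tuple therefore fits. By Lemma~\ref{lem:cover}, its cell of type $U$ shrinks by a factor of at least $g_\ell/2$. That cell starts with size at most $kp$, never grows along the path, and is never empty. So the limit on refinements in Algorithm~\ref{alg:forest} is not exceeded. This limit is at most $\log(kp)/\log q_\ell\le\lambda_\ell\le\lambda_2$ for each type, and so the path ends at depth at most $K\lambda_2$.

\emph{Counting subintervals.} A flagged pair enters a group only in the round in which that group and its children are created. It leaves only when the group is merged, which deletes those children. By induction on depth, a node that is ever on the path is on it from its birth until its deletion. Since flags are permanent, it is responsible during an initial segment of its life, possibly empty.

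Each merge increases $\lfloor\log_2(\text{size})\rfloor$, so a pair belongs to at most $G$ groups over time. Thus each node has at most $G$ children that are ever on the path, and at most $(G+1)^{K\lambda_2}=M$ nodes are ever responsible. Their periods of responsibility partition the interval, and Lemma~\ref{lem:stable} applies to each. The bounds on $b_k$ and $M$ are in \eqref{eq:size}. \qed

\subsection*{S6\quad Proof of Theorem~\ref{thm:regret}}

There are at most $p$ stages by \eqref{eq:size}, so the running time follows from Theorem~\ref{thm:decomp}. Fix a stage $m$ and put $\varepsilon_t=y_t-\widehat y_t^{\,m-1}$. Let $J$ be an initial segment of the life of a feature map $\phi$.

\emph{Aggregation.} The function $z\mapsto\exp\{-(y-z)^2/8\}$ is concave on $[-1,1]$ when $|y|\le1$. Hence the update does not increase the total weight of the live maps. At most $e^R$ maps are born, each with weight one, so $W_\phi\le e^R$ at all times. It follows that
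\[
\sum_{t\in J}(y_t-\widehat y_t^{\,m})^2\le\sum_{t\in J}(y_t-\widehat y_t^{\,\phi})^2+8R .
\]

\emph{Gradient steps.} Fix a vector $\theta$. Put $a_t=y_t-\widehat y_t^{\,\phi}$ and $z_t=\widehat y_t^{\,m-1}+\ip\theta{\phi(t)}$. Clipping moves a prediction towards $y_t$ without passing it, so
\[
2a_t\ip{\vartheta_\phi-\theta}{\phi(t)}\le2a_t(\widehat y_t^{\,\phi}-z_t)\le(y_t-z_t)^2-a_t^2 .
\]
The update increases $\|\vartheta_\phi-\theta\|^2$ by the left side plus $a_t^2\|\phi(t)\|^2\le4\|\phi(t)\|^2$. Summing over $J$ and using the aggregation bound gives
\begin{equation}\label{eq:weak}
\sum_{t\in J}(y_t-\widehat y_t^{\,m})^2\le\sum_{t\in J}\big(\varepsilon_t-\ip\theta{\phi(t)}\big)^2+\|\theta\|^2+4b_k+8R .
\end{equation}

\emph{Contraction.} Let $\beta\in\mathcal B$ and $u_t=x_t^\top\beta-\widehat y_t^{\,m-1}$. This is a $k$-sparse combination of the inputs to stage $m$, with coefficients at most $\kappa$ in absolute value. Split $I$ by Theorem~\ref{thm:decomp}, and let $J$ be one subinterval. Take norms and inner products of sequences over $J$. We have $u_t=\sum_S\ip{\phi_S(t)}{\theta_S}$ and $\|\theta_S\|^2\le8\nu^{-2}(\|u\|^2+1)$.

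Apply \eqref{eq:weak} to each of the $K-1$ maps with $\theta=Kc_0\theta_S$, and once more with $\theta=0$. Average these $K$ inequalities, using $\sum_{t\in J}\ip\theta{\phi(t)}^2\le b_k\|\theta\|^2$. Since $8\nu^{-2}K^2c_0^2(b_k+1)=c_0$, we obtain
\[
\sum_{t\in J}(y_t-\widehat y_t^{\,m})^2\le\|\varepsilon\|^2-2c_0\ip\varepsilon u+c_0(\|u\|^2+1)+4b_k+8R .
\]
Let $\Reg^m$ denote the regret of stage $m$ against $\beta$. Then $\Reg_J^{m-1}=\|\varepsilon\|^2-\|\varepsilon-u\|^2=2\ip\varepsilon u-\|u\|^2$. Subtracting $\|\varepsilon-u\|^2$ from both sides and summing over the subintervals gives
\[
\Reg_I^m\le(1-c_0)\Reg_I^{m-1}+M(1+4b_k+8R).
\]
As $\Reg_I^0\le T$, the last stage has regret at most $1+c_0^{-1}M(1+4b_k+8R)\le\Psi$. For a changing comparator, add this bound over the intervals on which it is constant. \qed

\subsection*{S7\quad Proof of Theorem~\ref{thm:stat}}

For (1), let $z_t$ be bounded and determined by $Z_t$, $x_t$ and the past. Then $E(y_t-z_t)^2=E(y_t-m_t)^2+E(z_t-m_t)^2$. Apply this to $\widehat y_t$ and to $x_t^\top\beta$, and take expectations in Theorem~\ref{thm:regret}. For the last assertion, note that $x_t^\top\beta_*=m_t$ for $t\ge\tau$.

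For (2), the prediction rule of round $t$ is independent of $(x_t,y_t)$. By convexity, $E\{y-\bar f(x)\}^2\le T^{-1}\sum_tE(y_t-\widehat y_t)^2$. Theorem~\ref{thm:regret} with $I=[T]$ completes the proof. \qed

\end{document}
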